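# Möbius invariance and universality of three-dimensional loop-erased random walk

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the scaling limit of loop-erased random walk on $\mathbb Z^3$ is covariant under the full conformal group of $\mathbb R^3\cup\{\infty\}$, inversions included. This is deduced from a universality theorem: any Markov chain that approximates three-dimensional Brownian motion, and whose independent copies meet with uniformly positive probability, has the same loop-erased scaling limit. Neither reversibility nor a rate of convergence is required. As a further application, the wired uniform spanning tree is shown to have the same scaling limit on every periodic three-dimensional graph.

## 1. Introduction

Loop-erased random walk (LERW) was introduced by Lawler [11]. By work of Pemantle [16] and Wilson [20], it describes the branches of the uniform spanning tree (UST). In the plane its scaling limit is the conformally invariant curve $\mathrm{SLE}_2$ [13, 18]. Yadin and Yehudayoff [21] showed that the same limit arises on any planar graph whose random walk approximates Brownian motion.

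No continuum description is available in three dimensions. Kozma [10] proved that LERW on $2^{-n}\mathbb Z^3$ converges, and that the limit is invariant under rotations and dilations. The limit is a simple curve [17] with Hausdorff dimension in $(1,5/3]$ [19], and convergence holds in the natural parametrisation [14]. Angel, Croydon, Hernandez-Torres and Shiraishi [3] obtained a scaling limit for the whole UST of $\mathbb Z^3$, using the framework of spatial trees developed by Barlow, Croydon and Kumagai [4].

These results leave open whether the limit is conformally invariant, and whether it depends on the lattice. Kozma's method compares two graphs that can be stitched into a single graph satisfying a quantitative isotropy condition, and he proposed it as a tool towards universality. We are not aware of an earlier proof of invariance under inversion, or of a three-dimensional counterpart of [21]. This article supplies both.

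Curves are considered up to increasing reparametrisation, with the uniform metric [1], and discrete paths are interpolated linearly. We write LE for chronological loop-erasure and $\tau_A$ for the exit time from $A$. Balls $B(z,r)$ are Euclidean, and $\mathbb S^3=\mathbb R^3\cup\{\infty\}$ carries the spherical metric. An open set is *regular* if it has an exterior cone at each boundary point (at $\infty$, after an inversion).

Let $D\subseteq\mathbb S^3$ be open, connected and regular, with $D=\mathbb S^3$ allowed. Take $x\in D\cap\mathbb R^3$ and $y\in D\setminus\{x\}$, and let $x_\delta,y_\delta$ be nearest points of $\delta\mathbb Z^3$. Run simple random walk from $x_\delta$, conditioned to reach $y_\delta$ before leaving $D$, and stop it there. If $y=\infty$, condition it never to leave $D$. Let $\gamma_\delta$ be its loop-erasure, viewed as a curve in $\mathbb S^3$.

**Theorem 1.1.**

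(a) *As $\delta\to0$, the law of $\gamma_\delta$ converges to a law $\mu_D^{x,y}$ on simple curves from $x$ to $y$.*

(b) *For every Möbius transformation $m$ of $\mathbb S^3$ with $m(x)\neq\infty$,*
$$m_*\mu_D^{x,y}=\mu_{m(D)}^{m(x),m(y)}.$$

(c) *The scaling limit $\mu_{\mathbb S^3}^{0,\infty}$ of infinite LERW is preserved by the inversion $u\mapsto u/|u|^2$ followed by time reversal.*

As in the treatment of trees in [4], we keep a discrete object separate from its position in space. A *spatial chain* is a Markov chain on a countable set $V$, together with a map $\phi:V\to\mathbb R^3$ that need not be injective. Geometric statements about states refer to their images under $\phi$. Loops and intersections are always understood in $V$.

**Definition 1.2.** A sequence $(X^n)$ of spatial chains is *admissible* if the following hold.

(A1) On each bounded set, the states become dense and the length of the longest jump tends to zero. For each ball $B$ and all states $x_n\to x\in B$, the curve $X^n[0,\tau_B]$ started from $x_n$ converges in law to Brownian motion started from $x$ and stopped on leaving $B$.

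(A2) There exist $c_0>0$ and a closed Lebesgue-null set $N$ such that each point outside $N$ has a neighbourhood in which all balls $B=B(z,2r)$ satisfy
$$\liminf_{n\to\infty}\ \inf_{u,v\in B(z,r)}\mathbf P\big(X^n[0,\tau_B)\cap Y^n[0,\tau_B)\neq\emptyset\big)\ge c_0 .$$
Here $X^n,Y^n$ are independent copies of the chain started from $u,v$.

**Theorem 1.3.** *Let $U\subset\mathbb R^3$ be bounded, open and regular, and let $x\in U$. There is a law $\nu_U^x$ on simple curves from $x$ to $\partial U$ with the following property. For every admissible sequence started from states $x_n\to x$, the law of $\mathrm{LE}(X^n[0,\tau_U])$ converges to $\nu_U^x$.*

**Remark 1.4.** By a *periodic graph* we mean a connected graph $G$ in $\mathbb R^3$ with positive conductances, invariant under a lattice of translations of rank three, with finitely many orbits of vertices and edges. After a linear map, we may assume that its random walk has isotropic limiting covariance. The walks on $\delta G$ are then admissible. Indeed, (A1) is the classical invariance principle. Gaussian heat kernel bounds [7] make the Green function of a ball comparable to $(1+|u-v|)^{-1}$ away from its boundary, in lattice units, and (A2) follows by the second moment method.

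Condition (A2) cannot be dropped. Adding a clock to the state space preserves (A1) and removes all loops.

Our last result concerns the spanning tree generated by Wilson's algorithm, with all states outside $U$ as the root. For a walk on a graph this is the wired UST, weighted by the conductances. Write $\gamma_v$ for the branch from $v$ to $U^c$. On $\delta G$, let $\mathcal B_\delta$ consist of all branches together with the constant curves on $\partial U$. Let $\mu_\delta$ be the uniform probability measure on $\{\gamma_v:v\in U\}$.

**Theorem 1.5.**

(a) *Let $U$ be bounded, open and regular, and let $x_1,\dots,x_k\in U$ be distinct. For every admissible sequence and all states $x_i^n\to x_i$, the branches $(\gamma_{x_i^n})_{i\le k}$ converge jointly in law. The limit depends only on $U,x_1,\dots,x_k$.*

(b) *If $U$ is a bounded Lipschitz domain and $G$ is a periodic graph, then $(\mathcal B_\delta,\mu_\delta)$ converges in law, in the Hausdorff and Prohorov metrics over the space of curves. The limit does not depend on $G$.*

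**Remark 1.6.** Part (b) concerns the embedded tree, as in [2, 18], and its volume measure. We make no claim about the graph metric. It is not determined by (A1) and (A2), since edges may be subdivided arbitrarily.

The strategy for Theorem 1.3 is Kozma's. One model is turned into another a cube at a time, in random order, and the error is bounded by an expected number of quasi-loops, a notion due to Schramm [18]. Two new ingredients remove the need for quantitative hypotheses.

The first is a Beurling-type estimate valid for the loop-erasure at all times simultaneously; compare [10, 17] for earlier estimates of this kind. Its proof uses an exchange argument of Lyons, Peres and Schramm [15] to create capacity, and the observation that an initial segment of small capacity is unlikely to be hit.

The second is the use of spatial chains, which resemble the spatial trees of [4]. Because $\phi$ need not be injective, two chains can be glued along overlapping sheets, and no stitching is needed. Moreover, a Möbius map changes only $\phi$. The passage from finitely many branches to the whole tree uses the covering and filling-in scheme of [4, Section 2] and [5].

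Section 2 contains the estimates for loop-erased walks. Theorem 1.3 is proved in Section 3, Theorem 1.1 in Section 4, and Theorem 1.5 in Section 5. The letters $c,C$ denote positive constants that may vary between occurrences. They depend on the admissible sequence only through $c_0$.

## 2. LERW estimates

In this section we fix an admissible sequence and drop the superscript $n$. All paths are stopped on leaving a fixed large ball. The phrase "for large $n$" is meant uniformly over centres and starting states in a bounded set, and over radii in a compact subset of $(0,\infty)$. By compactness, (A1) transfers Brownian hitting estimates for balls to the chain with this uniformity.

**Lemma 2.1.**

(a) *There exists $c_1>0$ such that, for large $n$, two independent copies of $X$ started in $B(z,r)$ intersect before leaving $B(z,2r)$ with probability at least $c_1$.*

(b) *For each $\lambda>0$ there exists $\kappa>0$ such that, for large $n$, every $f:V\to[0,1]$ that is harmonic for $X$ in $B(z,r)$ has oscillation at most $\lambda$ on $B(z,\kappa r)$.*

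*Proof.* (a) We may assume that the centres, radii and starting points converge. Fix a small $s>0$. At least $c(r/s)^3$ points $u\in4s\mathbb Z^3\cap B(z,r/2)$ are at distance at least $r/10$ from both starting points, and are such that (A2) applies to $B(u,2s)$. Let $I$ count those $u$ for which both chains reach $B(u,s)$ before leaving $B(z,2r)$, and then intersect before leaving $B(u,2s)$.

Each chain reaches a given ball with probability at least $cs/r$. It reaches two given balls with probability at most $Cs^2/(r(|u-u'|+s))$. Hence $\mathbf EI\ge cr/s$ and $\mathbf EI^2\le C(r/s)^2$, so that $\mathbf P(I>0)\ge c_1$.

(b) Suppose that $f$ is harmonic in $B(z,2r)$ and takes values in $[0,1]$ on $B(z,3r)$. Start the two chains at $u,v\in B(z,r)$. If they intersect, then the first visits $\{f\le1/2\}$ or the second visits $\{f\ge1/2\}$. The maximal inequality gives
$$c_1\le2(1-f(u))+2f(v).$$
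Thus dividing the radius by three reduces the oscillation by a factor $1-c_1/2$, and we iterate. ∎

Fix $z$ and $R$, and write $B_s=B(z,s)$. For a set of states $A$, define
$$f_A(v)=\mathbf P_v(X\text{ hits }A\cap B_R\text{ before leaving }B_{2R}),\qquad \operatorname{cap}(A)=\inf_{v\in B_R}f_A(v).$$

**Lemma 2.2.** *For all $\lambda,b\in(0,1/10)$ there exists $\theta>0$ such that the following holds for large $n$. If $y\in B_{3R/2}$ is at distance at least $bR$ from $A\cap B_R$, and $f_A(y)\ge\lambda$, then $\operatorname{cap}(A)\ge\theta$.*

*Proof.* By Lemma 2.1(b), $f_A\ge\lambda/2$ on $B(y,\kappa bR)$. From any state in $B_R$, the chain reaches this ball before leaving $B_{2R}$ with probability at least $c\kappa b$. Apply the strong Markov property. ∎

We also need the following converse to the second moment method, which goes back to Fitzsimmons and Salisbury [8].

**Lemma 2.3** (see [15, Theorem 3.1]). *Let $X,Y$ be independent, possibly killed, Markov chains on a countable set, whose paths intersect with probability $p>0$. There are deterministic weights $w(i,j,v)\ge0$ such that*
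$$S=\sum_{i,j}w(i,j,X_i)\mathbf 1_{\{X_i=Y_j\}}$$
*satisfies $0<\mathbf ES<\infty$ and $\mathbf ES^2\le64p^{-1}(\mathbf ES)^2$.*

Consider self-avoiding paths of the chain that start outside $B_R$. Call such a path *thin* if its capacity is less than $\theta$ and none of its vertices, except possibly the last, lies in $B_{R/2}$. Initial segments of thin paths are thin. Write $\operatorname{th}(\zeta)$ for the longest thin initial segment of $\zeta$.

Let $L_t$ be the loop-erasure of the trajectory up to time $t$. We call $t$ *bad* if $L_t$ is thin and $X_t\in B_{R/2}$. The following observation will be used twice:
$$\text{if }\operatorname{th}(L_s)\ne L_s\text{ and }X\text{ avoids }\operatorname{th}(L_s)\text{ during }(s,t],\text{ then }L_t\text{ is not thin.}\tag{2.1}$$
Indeed, $\operatorname{th}(L_s)$ together with the next vertex of $L_s$ is still an initial segment of $L_t$.

**Lemma 2.4.** *For each $\lambda>0$ there exists $\theta>0$ such that the following holds for large $n$. Condition on any past trajectory that starts outside $B_R$ and ends in $B_{R/3}\cup(B_{3R}\setminus B_R)$. Then the probability of a subsequent bad time before the chain leaves $B_{16R}$ is at most $\lambda$.*

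*Proof.* It is enough to obtain the bound $C\lambda$.

Suppose first that the current position is in $B_{R/3}$. The thin part of the current loop-erasure is then a proper initial segment, at distance at least $R/10$ from the chain. If $\theta$ is small, Lemma 2.2 shows that it is hit before the exit from $B_R$ with probability at most $\lambda$. If it is not hit, then by (2.1) no bad time precedes that exit.

A *trial* begins when the chain enters $B_{0.9R}$ after having been outside $B_R$, and ends when it next leaves $B_R$. All remaining bad times belong to trials. The expected number of trials before leaving $B_{16R}$ is at most $C$. We therefore consider a single trial, beginning at time $s$, and work conditionally on its past.

*Step 1: creating capacity.* Let $M$ be a large integer and put $r=R/(100M)$. For $0\le k<M$, the $k$th *attempt* begins at the first time $T$ in the trial at which the chain enters $B_{0.8R-20kr}$. Put $y=X_T$. Let $T'$ and $T''$ be the subsequent exit times from $B(y,2r)$ and $B(y,10r)$. Let $\Gamma$ be the longest common initial segment of $L_{T'}$ and $L_{T''}$.

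Say that a path *exits inwards* if it leaves $B(y,10r)$ at a point within distance $|y-z|-5r$ of $z$. The attempt *succeeds* if $X$ exits inwards and $\operatorname{cap}(\Gamma)\ge\theta$. We claim that, if $\theta$ is small depending on $M$, then
$$\mathbf P(\text{success}\mid X[0,T])\ge c_2,\tag{2.2}$$
where $c_2>0$ does not depend on $M$.

Let $Y$ be an independent copy of the chain, started anywhere in $B(y,r)$ and stopped on leaving $B(y,10r)$. Apply Lemma 2.3 to $X$ after time $T$ and to $Y$, both killed on leaving $B(y,2r)$. By Lemma 2.1(a), $p\ge c_1$.

Condition on $X[0,i]$ and $Y[0,j]$, where $X_i=Y_j$ and neither chain has been killed. The two futures, up to their exits from $B(y,10r)$, are independent and identically distributed. Each exits inwards with probability at least $c$. For each future, record the smallest index of a vertex of $L_i$ that it visits. Let $E_{ij}$ be the event that both exit inwards and that the index recorded by $Y$ is at most the one recorded by $X$. By symmetry, $E_{ij}$ has conditional probability at least $c^2/2$.

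On $E_{ij}$, the part of $L_i$ up to the index recorded by $X$ survives until time $T''$. It is therefore contained in $\Gamma$, and so $Y$ hits $\Gamma$. Let $S'\le S$ be the sum obtained by inserting the factors $\mathbf 1_{E_{ij}}$ in $S$. Then
$$\mathbf P(X\text{ exits inwards},\ Y\text{ hits }\Gamma)\ge\mathbf P(S'>0)\ge\frac{(\mathbf ES')^2}{\mathbf ES^2}\ge2c_2 .$$

Now fix a state $y_0$ at distance $5R/4+o(1)$ from $z$. Start $Y$ from the entrance distribution on $B(y,r)$ of the chain from $y_0$, conditioned to reach that ball before leaving $B_{2R}$. With probability at least $c_2$, the path $X$ exits inwards and $\mathbf P(Y\text{ hits }\Gamma\mid X)\ge c_2$. In that case $f_\Gamma(y_0)\ge cc_2/M$, and Lemma 2.2 gives (2.2).

The attempts occupy disjoint time intervals, and all of them end before the chain reaches $B_{R/2}$ in this trial. Choose $M$ with $(1-c_2)^M\le\lambda$. The probability of reaching $B_{R/2}$ with no success is then at most $\lambda$.

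*Step 2: keeping capacity.* Consider the first successful attempt, and set
$$A_1=\operatorname{th}(L_s)\cap B_{0.85R},\qquad A_2=\operatorname{th}(L_{T''})\setminus B(X_{T''},r).$$
Both sets have capacity less than $\theta$. The first is determined at time $s$ and the second at time $T''$, and each is then at distance at least $r$ from the chain. Decrease $\theta$ if necessary. By Lemma 2.2, outside an event of probability $2\lambda$, the trial avoids $A_1$ after time $s$ and avoids $A_2$ after time $T''$.

Since $\operatorname{cap}(\Gamma)\ge\theta$, the path $\operatorname{th}(L_{T''})$ is a proper initial segment of $\Gamma$, and hence of $L_{T'}$. It therefore consists of an initial segment of $\operatorname{th}(L_s)$, followed by vertices visited during $[s,T']$. The latter vertices are at distance at least $|y-z|-2r-o(1)$ from $z$. As the exit was inwards, they belong to $A_2$. So do the vertices of $\operatorname{th}(L_{T''})$ outside $B_{0.85R}$.

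Thus $\operatorname{th}(L_{T''})\subseteq A_1\cup A_2$, and by (2.1) the rest of the trial contains no bad time. Altogether, the trial contains a bad time with probability at most $3\lambda$. ∎

**Proposition 2.5.** *For each $q>0$ there exist $c,C$ such that the following holds for $0<s<\rho$ and large $n$. Start $X$ outside $B(z,\rho)$. With probability at least $1-C(s/\rho)^q$, for every $t$ such that $L_t$ meets $B(z,s)$, its initial segment $\zeta$ up to the first visit to that ball satisfies*
$$\sup_{v\in B(z,s)}\mathbf P_v\big(\text{an independent copy leaves }B(z,\rho)\text{ before hitting }\zeta\big)\le C(s/\rho)^c.\tag{2.3}$$

*Proof.* Put $J=\lfloor\log_8(\rho/s)\rfloor$ and $\rho_j=8^{-j}\rho$ for $j\le J$. From its first entrance to $B_{\rho_0}$, divide the trajectory into *passages*. A passage from level $j$ ends at level $j-1$ when the chain leaves $B_{\rho_{j-1}}$. If $j<J$ and the chain first enters $B_{\rho_{j+1}}$, it ends at level $j+1$ instead. The second outcome has conditional probability $1/9+o(1)$. By comparison with a biased random walk, the number $H$ of passages from levels $0,\dots,J$ satisfies $\mathbf P(H>k)\le Ce^{-ck}$, uniformly in $J$.

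For $0\le j<J$, call scale $j$ *spoiled* if there is ever a bad time for $R=\rho_j/2$. Such a time lies in a passage from level $j$ or $j+1$. By Lemma 2.4, each passage contains a bad time with conditional probability at most $2\lambda$. It spoils at most two scales. So, for any integer $A$,
$$\mathbf P(\text{at least }J/2\text{ scales are spoiled})\le Ce^{-cAJ}+2^{AJ}(2\lambda)^{J/4}.$$
Choosing first $A$ and then $\lambda$, we make this at most $C8^{-qJ}$.

Every initial segment of $L_t$ equals $L_{t'}$ for some $t'\le t$. Hence $\zeta$ has capacity at least $\theta$ at every unspoiled scale $j$. At such a scale, an independent copy hits $\zeta$ between its exits from $B_{\rho_{j+1}}$ and $B_{\rho_j}$ with conditional probability at least $\theta$. The left-hand side of (2.3) is therefore at most $(1-\theta)^{J/2}$. ∎

Now fix $U$ and $x_n\to x$ as in Theorem 1.3, and put $\gamma=L_{\tau_U}$. Given $0<\varepsilon<\eta$, let $Z$ be the set of $z\in\varepsilon\mathbb Z^3$ at distance greater than $\eta$ from $U^c\cup\{x\}$. We say that $\gamma$ has a *quasi-loop at $z$* if it visits $B(z,3\varepsilon)$, then leaves $B(z,\eta)$, and then visits $B(z,3\varepsilon)$ again.

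**Proposition 2.6.** *There exist $c>0$ and $C=C(U,\eta)$ such that, for all small $\varepsilon$,*
$$\limsup_{n\to\infty}\sum_{z\in Z}\mathbf P(\gamma\text{ has a quasi-loop at }z)\le C\varepsilon^c .$$

*Proof.* Call a step of $X$ a *large erasure* if it erases a loop of diameter at least $\eta/2$ from the current loop-erasure. We first show that
$$\mathbf E[\text{number of large erasures before }\tau_U]\le C.\tag{2.4}$$

Mark the first vertex of $L_t$, and then, repeatedly, the next vertex at distance at least $\eta/16$ from the last mark. The number of marks rises by at most one in a step, and falls by at least two at a large erasure. Group its changes into alternating runs of rises and falls, of total sizes $r_1,f_1,r_2,f_2,\dots$. The number of large erasures is at most $\sum(f_i-1)$, which is at most $\sum(r_i-1)$.

Between consecutive rises in a run, the chain is displaced by at least $\eta/16$. By (A1) and the Markov property, the maximal number of non-overlapping such displacements before $\tau_U$ has a geometric tail. This proves (2.4).

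Say that $t$ is a *return at $z$* if $X_t\in B(z,3\varepsilon)$ and $L_t$ leaves $B(z,\eta)$ after its first visit to $B(z,3\varepsilon)$. Let $\zeta(t,z)$ be the part of $L_t$ up to that first visit. A return is *new* if it is the first at $z$, or if the chain has left $B(z,\eta)$ since the previous one.

Apply Proposition 2.5 with $(s,\rho,q)=(3\varepsilon,\eta,7)$. Write the resulting exponent in (2.3) as $4a$, where we may assume $a<1$. Apply it again with $(s,\rho,q)=(3\varepsilon,\varepsilon^{1-a},7/a)$. By a union bound over $Z$, outside an event of probability $C\varepsilon^4$, every return $(t,z)$ has the following two properties:

(i) the chain from $X_t$ leaves $B(z,\eta)$ before hitting $\zeta(t,z)$ with probability at most $C\varepsilon^{4a}$;

(ii) it hits $\zeta(t,z)$ before leaving $B(z,\varepsilon^{1-a})$ with probability at least $1/2$.

Let $I$ count the new returns $(t,z)$, with $z\in Z$ and $t<\tau_U$, that satisfy (i) and (ii). Whether $(t,z)$ is counted is determined at time $t$.

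If the event in (ii) occurs, then a vertex outside $B(z,\eta)$ is erased while the chain is still in $B(z,\varepsilon^{1-a})$. This is a large erasure. A given large erasure arises in this way from at most $C\varepsilon^{-3a}$ points $z$, and from at most one new return at each. Hence (2.4) gives
$$\mathbf EI\le C\varepsilon^{-3a}.$$

Suppose now that $\gamma$ has a quasi-loop at $z$. Then there is a return $t$ at $z$ after which $X$ avoids $\zeta(t,z)$ until $\tau_U$. Let $t_0\le t$ be the last new return at $z$, so that $X[t_0,t]\subset B(z,\eta)$. If $X$ hit $\zeta(t_0,z)$ during $(t_0,t]$, then $L_t$ would be an initial segment of $\zeta(t_0,z)$ followed by vertices of $B(z,\eta)$, and $t$ would not be a return. So $\zeta(t_0,z)=\zeta(t,z)$, and the event in (i) occurs at $t_0$.

The sum in the statement is therefore at most
$$C\varepsilon^{4a}\,\mathbf EI+C\varepsilon^4|Z|\le C\varepsilon^a .$$
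∎

## 3. Universality of the scaling limit

In this section we prove Theorem 1.3, for fixed $U$ and $x$. We begin with an elementary fact about the ends of loop-erased paths.

**Lemma 3.1.** *Suppose that $\sigma'\le\sigma\le\tau$ and $X[\sigma,\tau]\cap X[0,\sigma')=\emptyset$. Then $L_\sigma$ and $L_\tau$ agree except for final segments contained in $X[\sigma',\tau]$.*

*Proof.* They agree up to the first vertex of $L_\sigma$ that belongs to $X[\sigma,\tau]$. This vertex is not visited before time $\sigma'$. The later vertices of either path are visited after its first visit. ∎

**Lemma 3.2.** *For an admissible sequence, the laws of $\gamma=L_{\tau_U}$ are tight. Every subsequential limit is a simple curve from $x$ that meets $\partial U$ only at its end.*

*Proof.* By (A1) and regularity, $X[0,\tau_U]$ converges to stopped Brownian motion. The edges of $\gamma$ are edges of this path, taken in chronological order. Thus, for each $r>0$, $\gamma$ has no more disjoint subarcs of diameter $r$ than the walk has. This gives tightness, by the compactness criterion of [1].

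Proposition 2.6 excludes loops of a limit curve based in $U\setminus\{x\}$. Returns to $x$, and visits to $\partial U$ before the end, are excluded because the stopped Brownian path has none. ∎

Next we change the chain inside a ball. Let $W=B(z,3r)$, with $\overline W\subset U$. Let $\alpha$ be the part of $\gamma$ before its first visit to $W$, and $\beta$ the part after its last visit. If $\gamma$ avoids $W$, set $(\alpha,\beta)=(\gamma,\emptyset)$. The next lemma is a qualitative version of the local step in [10]. The auxiliary chain in its proof is related to Cao's partial loop-erasure [6].

**Lemma 3.3.** *Suppose that two admissible sequences have the same states outside $B(z,r)$, and the same transition probabilities from those states. Suppose that their starting states are equal, or that both converge to $z$. Then the total variation distance between the two laws of $(\alpha,\beta)$ tends to zero.*

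*Proof.* We first show that, from starting states converging to the same point of $\overline B(z,2r)$, the two exit distributions from $W$ are asymptotically equal in total variation.

Let $f_n,f_n'$ be the probabilities, for the two chains, of leaving $W$ in an arbitrary set $A_n$ of states. By Lemma 2.1(b), along a subsequence they converge locally uniformly in $W$ to continuous functions $F,F'$. By (A1), these have the mean value property and so are harmonic. At a state outside $B(z,r)$, the difference $|f_n-f_n'|$ is at most the probability of entering $B(z,r)$ before leaving $W$. Hence $F-F'$ tends to zero at $\partial W$, and $F=F'$. This proves the claim.

Now form an auxiliary path from each chain. Replace each maximal run of states in $W$, preceded by $u$ and followed by $v$, with a single new state $[u,v]$. If the chain starts in $W$, first prefix a dummy state regarded as outside $W$. The auxiliary path is a Markov chain, and we regard its new states as lying in $W$.

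Run the two original chains together until they enter $B(z,2r)$, couple their next exits from $W$ optimally, and repeat. The number of repetitions before $\tau_U$ is tight. So the two auxiliary paths coincide with probability $1-o(1)$.

It remains to check that passing to the auxiliary chain does not change the law of $(\alpha,\beta)$. Let $g$ be the Green function of the chain killed outside $U$. Write $g[A]$ for its principal submatrix on $A\cap U$, and $p(\cdot)$ for the product of the transition probabilities along a path. We use the standard formula [12, Chapter 9]
$$\mathbf P(\gamma=\zeta)=p(\zeta)\det g[\zeta].\tag{3.1}$$
The determinant is the product of the diagonal Green function values obtained by killing the vertices of $\zeta\cap U$ one at a time, in any order.

Kill the vertices of $\alpha\cup\beta$ first, and sum over the middle part of $\gamma$. For $\beta\neq\emptyset$, the probability of the pair $(\alpha,\beta)$ is then
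$$p(\alpha)\,p(\beta)\,\det g[\alpha\cup\beta]\;H(\alpha,\beta).$$
Here $H(\alpha,\beta)$ is the total weight of walks from the end of $\alpha$ to the start of $\beta$ whose intermediate states lie in $U\setminus(\alpha\cup\beta)$, the first and last of them in $W$. All four factors are the same for the auxiliary chain. For $\beta=\emptyset$, the conclusion follows directly from (3.1). ∎

We now glue two admissible sequences $X^{1,n}$ and $X^{2,n}$, started from $x_n^1,x_n^2\to x$. Tile space by cubes of side $\varepsilon$ centred on $\varepsilon\mathbb Z^3$. A *colouring* $\omega$ gives colour 1 or 2 to each cube within distance one of $U$, and colour 1 to all other cubes.

For $0<w<\varepsilon/2$, let $O_i$ be the open $w$-neighbourhood, in the maximum norm, of the cubes of colour $i$. The state space of the *glued chain* is the disjoint union, over $i=1,2$, of the states of $X^{i,n}$ lying in $O_i$. From a state of type $i$, it makes a step of $X^{i,n}$. If this step lands outside $O_i$, it is redirected to a state of the other type at distance $o(1)$ from the landing point. The chain starts from $x_n^1$ if this is one of its states, and from $x_n^2$ otherwise.

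**Lemma 3.4.** *For fixed $\varepsilon$, there is a sequence $w_n\to0$ for which the glued chains are admissible for every colouring. The constant in (A2) may be taken to be the smaller of the two original constants.*

*Proof.* First fix $w$. After a redirection, the chain must travel a distance $w-o(1)$ before the next one. The sets $O_i$ are regular. By (A1) and the strong Markov property, the pieces between redirections converge to the pieces of a Brownian path between its alternate exits from $O_1$ and $O_2$. Only finitely many such pieces precede the exit from a ball. Thus (A1) holds for fixed $w$, locally uniformly in the starting state.

There are finitely many colourings, so a diagonal argument gives (A1) when $w_n\to0$ sufficiently slowly. We also take $w_n\ge2\max_i|x_n^i-x|$, so that the starting state is well defined.

On a compact subset of an open cube, the glued chain coincides for large $n$ with one of the original chains. Hence (A2) holds once the faces of the cubes are added to the two exceptional sets. ∎

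In particular, Proposition 2.6 applies to the glued chains, with constants independent of $\varepsilon$ and $\omega$. Let $p_n(\omega,K)$ be the probability that the loop-erasure of the glued chain, stopped on leaving $U$, has no vertex in $K$.

**Proposition 3.5.** *For every compact $K\subset U\setminus\{x\}$,*
$$\lim_{\eta\to0}\limsup_{\varepsilon\to0}\limsup_{n\to\infty}\ \max_{\omega,\omega'}|p_n(\omega,K)-p_n(\omega',K)|=0,$$
*where the maximum is over colourings that agree on all cubes centred within distance $\eta$ of $\partial K$.*

*Proof.* We change $\omega$ into $\omega'$ in four stages, according to the centre $z$ of the cube.

(i) *Cubes with $|z-x|\le\eta$.* Change these together, and apply Lemma 3.3 with $W=B(x,6\eta)$. The pair $(\alpha,\beta)$ contains every vertex of $\gamma$ in $K$, unless the chain returns to $W$ after visiting $K$. The error is at most $C(K)\eta+o(1)$.

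(ii) *Cubes with $\operatorname{dist}(z,U^c)\le\eta$.* Change these together, and couple the two chains until the time $\sigma$ at which they come within distance $2\eta$ of $U^c$. Let $\sigma'$ be the corresponding time for a larger distance $\eta'$. By regularity, the diameter of the Brownian path between its first approach within distance $s$ of $U^c$ and its exit from $U$ tends to zero in probability as $s\to0$.

Take $\eta'$ small, and then $\eta$ much smaller. By Lemma 3.1, with high probability both loop-erasures have the same vertices in $K$ as $L_\sigma$. The limiting error is bounded by a Brownian probability that does not depend on $\varepsilon$ and tends to zero with $\eta$.

(iii) *Cubes with $B(z,\eta)\subset K$.* Change these one at a time, using $W=B(z,3\varepsilon)$. Since $W\subset K$, the event that $\gamma$ avoids $K$ is determined by $(\alpha,\beta)$. By Lemma 3.3, the total error is $o(1)$ as $n\to\infty$.

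(iv) *The remaining cubes on which the colourings differ.* Their centres belong to $Z$, and $B(z,\eta)\cap K=\emptyset$. Let $Q_z(\omega)$ be the probability of a quasi-loop at $z$. With $W=B(z,3\varepsilon)$, the middle part of $\gamma$ can meet $K$ only if there is such a quasi-loop. By Lemma 3.3, changing this one cube from $\omega$ to $\tilde\omega$ changes $p_n$ by at most
$$Q_z(\omega)+Q_z(\tilde\omega)+o(1).$$

Suppose that there are $M\le C\varepsilon^{-3}$ such cubes. Change them in a uniformly random order $z_1,\dots,z_M$, producing colourings $\omega_0,\dots,\omega_M$. Given $\omega_{k-1}$, the point $z_k$ is uniform among $M-k+1$ choices. Given $\omega_k$, it is uniform among $k$ choices. By Proposition 2.6, the total error is at most
$$\sum_{k=1}^M\Big(\frac1{M-k+1}+\frac1k\Big)\max_\omega\sum_{z\in Z}Q_z(\omega)+o(1)\le C(U,\eta)\,\varepsilon^c\log(1/\varepsilon)+o(1).$$

Adding the four errors and taking the limits in the stated order proves the result. ∎

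*Proof of Theorem 1.3.* Subsequences of admissible sequences are admissible. By Lemma 3.2, it is therefore enough to consider two admissible sequences whose loop-erasures converge in law, to $\gamma^1$ and $\gamma^2$ say, and to show that these laws agree.

Let $K\subset U\setminus\{x\}$ be compact, and let $K_s$ be its closed $s$-neighbourhood, for small $s$. Take $\eta<s/2$. Let $\omega$ have colour 1 on the cubes centred within distance $\eta$ of $\partial K_{2s}$, and colour 2 on all other cubes within distance one of $U$. Write $\mathbf 1,\mathbf 2$ for the two colourings that are constant near $U$. Up to errors that vanish in the limit of Proposition 3.5,
$$p_n(\mathbf 1,K_{2s})\approx p_n(\omega,K_{2s})\le p_n(\omega,K_s)\approx p_n(\mathbf 2,K_s).$$
The two outer terms refer to the original chains and do not depend on $\varepsilon$ or $\eta$. It follows that
$$\mathbf P(\gamma^1\cap K_{2s}=\emptyset)\le\mathbf P(\gamma^2\cap K=\emptyset).$$

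Let $s\to0$, and then exchange the two sequences. We find that $\gamma^1$ and $\gamma^2$ avoid $K$ with the same probability. These probabilities determine the law of the trace in $U\setminus\{x\}$, and hence of its closure. A simple curve from $x$ is determined by its trace, so the laws agree. ∎

## 4. Möbius invariance

We return to the setting of Theorem 1.1. Fix a Möbius transformation $m$ with $m(y)=\infty$.

If $y\neq\infty$, let $S^\delta$ be simple random walk on $\delta\mathbb Z^3$ conditioned to hit $y_\delta$, and stopped there. This is the Doob transform by $h_\delta(u)=\mathbf P_u(\text{the walk hits }y_\delta)$. Standard Green function asymptotics [12, Chapter 4] give
$$h_\delta(u)=(c+o(1))\,\delta\,|u-y|^{-1},$$
uniformly outside any neighbourhood of $y$. If $y=\infty$, let $S^\delta$ be simple random walk.

In both cases we make $S^\delta$ into a spatial chain $X^\delta$ by taking $\phi=m$. The position of the absorbing state tends to infinity, so it plays no role in Definition 1.2.

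**Lemma 4.1.** *The chains $X^\delta$ are admissible along any sequence $\delta\to0$. Moreover, for all large $\Lambda'<\Lambda$,*
$$\limsup_{\delta\to0}\mathbf P\big(X^\delta\text{ returns to }B(0,\Lambda')\text{ after leaving }B(0,\Lambda)\big)\le C(m)\,\Lambda'/\Lambda.\tag{4.1}$$

*Proof.* If $y=\infty$, then $m$ is a similarity and the statements are classical. Suppose that $y\ne\infty$. The conditions on density and jump lengths follow from the uniform continuity of $m$ and $m^{-1}$ on $\mathbb S^3$.

Stop $S^\delta$ on leaving a bounded regular set at positive distance from $y$. Its law has density $h_\delta(\text{end})/h_\delta(\text{start})$ with respect to stopped simple random walk. It therefore converges to the Doob transform of Brownian motion by $|\cdot-y|^{-1}$. The image of this process under $m$ is a time-changed Brownian motion. This is the probabilistic form of the Kelvin transform [22].

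Brownian motion does not hit the point $m(\infty)$, so (A1) follows for starting positions converging to any other point. If they converge to $m(\infty)$, run the chain until it leaves a small ball about that point, which it does almost surely. Then apply the previous case and shrink the ball.

For (A2), take $N=\{m(\infty)\}$. On a small neighbourhood of any other point, $m^{-1}$ is close to a similarity, and $h_\delta$ varies by at most a factor of two. Thus (A2) follows from the intersection estimate for simple random walk.

Finally, $1/h_\delta(S^\delta_t)$ is a supermartingale, and $|m(u)|$ is comparable to $|u-y|^{-1}$ near $y$. The maximal inequality gives (4.1). ∎

*Proof of Theorem 1.1.* Put $\Omega=m(D)$, a neighbourhood of $\infty$, and put $U_\Lambda=\Omega\cap B(0,\Lambda)$ for large $\Lambda$. Up to a vanishing interpolation error, $m(\gamma_\delta)$ is the loop-erasure of $X^\delta$ conditioned on the event $E$ that it never leaves $\Omega$.

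Let $E_\Lambda\supseteq E$ be the event that $X^\delta$ leaves $U_\Lambda$ through $\partial B(0,\Lambda)$. By (4.1),
$$\limsup_{\delta\to0}\mathbf P(E_\Lambda\setminus E)\le C/\Lambda .$$
Since $\Omega$ is connected, $\lim_{\delta\to0}\mathbf P(E_\Lambda)$ is bounded below by a positive constant independent of $\Lambda$.

The event $E_\Lambda$ is determined by the endpoint of the loop-erasure stopped on leaving $U_\Lambda$. By Theorem 1.3, the law of this curve given $E_\Lambda$ converges to $\nu_{U_\Lambda}^{m(x)}$ conditioned to end on $\partial B(0,\Lambda)$.

Apply Lemma 3.1 with $\sigma'$ and $\sigma$ the exit times from $B(0,\Lambda^{1/2})$ and $B(0,\Lambda)$. By (4.1), outside an event of limiting probability at most $C\Lambda^{-1/4}$, the stopped and the complete loop-erasures agree except for final segments outside $B(0,\Lambda^{1/4})$. These segments have spherical diameter $O(\Lambda^{-1/4})$.

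The space of curves in $\mathbb S^3$ is complete. Letting $\Lambda\to\infty$, we conclude that the law of $m(\gamma_\delta)$ converges to a law $\hat\nu_\Omega^{m(x)}$ that depends only on $\Omega$ and $m(x)$. The limit is simple, because with probability arbitrarily close to one it agrees with a simple curve except for a final segment arbitrarily near $\infty$.

This proves (a), and shows that
$$m_*\mu_D^{x,y}=\hat\nu_{m(D)}^{m(x)}\qquad\text{whenever }m(y)=\infty.\tag{4.2}$$

For (b), let $m$ now be any Möbius map with $m(x)\ne\infty$, and choose $m'$ with $m'(m(y))=\infty$. By (4.2), the images of both $m_*\mu_D^{x,y}$ and $\mu_{m(D)}^{m(x),m(y)}$ under $m'$ equal $\hat\nu_{m'm(D)}^{m'm(x)}$. Hence the two laws coincide.

For (c), take distinct $a,b\in\mathbb R^3$. By (3.1), the probability of a loop-erased path $\zeta$ from $a_\delta$ to $b_\delta$ is proportional to $p(\zeta)\det g[\zeta]$, where $p$ and $g$ now refer to simple random walk on the whole lattice. This expression is invariant under reversal. So $\mu_{\mathbb S^3}^{b,a}$ is the reversal of $\mu_{\mathbb S^3}^{a,b}$.

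Choose $m$ with $m(0)=a$ and $m(\infty)=b$, and let $\iota$ be the inversion. By (b), the images of $\mu_{\mathbb S^3}^{0,\infty}$ under $m$ and $m\circ\iota$ are these two laws. Applying $m^{-1}$ gives (c). ∎

## 5. Scaling limit of the spanning tree

In this section we first add finitely many branches by Wilson's algorithm, and then show that the rest of the tree consists of small pieces.

*Proof of Theorem 1.5(a).* We show by induction that the branches converge to a universal family of simple curves, any two of which coincide after their first common point. The case $k=1$ is Theorem 1.3.

Assume the statement for $k$, and realise the convergence almost surely. Let $T_n$ and $T$ be the unions of $U^c$ with the discrete and the limiting branches respectively. Each limiting branch is contained in a Brownian path, so $x_{k+1}\notin T$ almost surely.

Run an independent chain $X$ from $x_{k+1}^n$ until its hitting time $\tau$ of $T_n$. Let $\sigma_\kappa$ be the first time at which it is within distance $\kappa$ of $T$. We claim that, for every $\eta>0$,
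$$\lim_{\kappa\to0}\limsup_{n\to\infty}\mathbf P\big(\operatorname{diam}X[\sigma_\kappa,\tau]>\eta\big)=0.\tag{5.1}$$

If $X_{\sigma_\kappa}$ is within distance $\kappa$ of $U^c$, this follows from regularity. Otherwise, for large $n$, it lies in a ball $B(z,3\kappa)$, with $z\in\kappa\mathbb Z^3$, that meets one of the discrete branches. Choose $\rho<\eta/3$ so small that $X$ is unlikely to come within distance $2\rho$ of $x_1,\dots,x_k$. Each branch has the law of a loop-erased chain. Apply Proposition 2.5 to it, with $s=3\kappa$ and $q=4$, and take a union bound over the $O(\kappa^{-3})$ centres $z$. This proves (5.1).

Let $U_\kappa$ be the complement of the union of the closed $\kappa$-grid cubes within distance $\kappa$ of $T$. It is bounded and regular, and takes finitely many values. The exit time from $U_\kappa$ lies between $\sigma_{3\kappa}$ and $\sigma_\kappa$. By Lemma 3.1 and (5.1), used at two scales, the paths $L_\tau$ and $L_{\tau_{U_\kappa}}$ agree with high probability except for final segments of small diameter.

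Conditionally on the first $k$ branches, Theorem 1.3 applies in $U_\kappa$. Letting $\kappa\to0$, we see that $L_\tau$ converges jointly with those branches to a universal limit. This limit is simple and meets $T$ only at its endpoint.

The new branch is $L_\tau$ followed by a final segment of an old branch, unless it has already left $U$. By the induction hypothesis, the limit of that segment is determined by its starting position. This completes the induction. ∎

The following lemma is the analogue of the filling-in lemma [4, Lemma 2.3]; see [3] for $\mathbb Z^3$. Proposition 2.5 takes the place of the planar Beurling estimate.

Let $G$ and $U$ be as in Theorem 1.5(b), and put $s_k=2^{-k}$. Choose increasing finite sets $D_k\subset U$, with $|D_k|\le Cs_k^{-3}$, such that every point of $U$ is within distance $s_k/2$ of $D_k$. Let $T_k$ be the union of $U^c$ and the branches from the vertices of $\delta G\cap U$ nearest to the points of $D_k$. Constants may now depend on $G$ and $U$.

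**Lemma 5.1.** *For large $k$ and all sufficiently small $\delta$, with probability at least $1-Cs_k$, every vertex in $U$ is joined to $T_k$ by a tree path of diameter at most $Cs_k^{1/2}$.*

*Proof.* By periodicity and scaling, the single-scale estimates in the proof of Proposition 2.5 hold for all centres and all radii at least $C_*\delta$. Here $C_*$ depends on $q$, and we take $q=70$. The proposition therefore holds whenever $s\ge C_*\delta$.

Let $j_*$ be the largest $j$ with $s_j\ge C_*\delta$. For $k\le j\le j_*$, write $s=s_j$. Apply the proposition with $\rho=s^{9/10}$,- to each of the $O(s^{-3})$ branches forming $T_j$, and
- to each $z\in s\mathbb Z^3$ within distance one of $U$ and at distance greater than $\rho$ from the start of that branch.

Outside an event of probability $Cs^{-6}s^7=Cs$, the following holds. Whenever such a branch meets $B(z,s)$, a walk from that ball hits it before leaving $B(z,\rho)$ with probability at least $1/2$.

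On this event, a walk from any $u\in U$ hits $T_j$ before moving a distance $C\rho$ with probability at least $cs^{1/10}$. If $u$ is within distance $10\rho$ of $\partial U$, this follows from the Lipschitz condition. Otherwise, a branch starting within distance $s$ of $u$ meets some $B(z,s)$ whose centre is at distance between $2\rho$ and $4\rho$ from the start of the branch. By the Green function bounds of Remark 1.4, the walk reaches this ball before moving a distance $10\rho$ with probability at least $cs/\rho$.

Iterating, the probability of moving a distance $s^{1/2}$ without hitting $T_j$ is at most $\exp(-cs^{-3/10})$. Use Wilson's algorithm to add the branches of $T_{j+1}$ or, if $j=j_*$, those of all remaining vertices. In either case $O(s^{-3})$ walks are run. So, outside an event of probability $Cs$, every vertex added is joined to $T_j$ by a path of diameter at most $Cs^{1/2}$. (Given $T_j$, the path from each starting vertex to $T_j$ has the law of a loop-erased walk stopped on $T_j$, whatever the order of the algorithm.)

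Summing the probabilities and the diameters over $j$ proves the lemma. ∎

*Proof of Theorem 1.5(b).* Let $\mathcal B_{\delta,k}$ consist of the final segments of the branches forming $T_k$, together with the constant curves on $\partial U$. This set is a continuous function of finitely many branches, so by part (a) it has a universal limit. By Lemma 5.1, its Hausdorff distance from $\mathcal B_\delta$ is at most $Cs_k^{1/2}$ with probability at least $1-Cs_k$. Letting $k\to\infty$ proves the convergence of $\mathcal B_\delta$.

Next, apply part (a) to $D_k$ together with any finite number of independent uniform points of $U$. This gives the convergence of all moment measures of $\mu_\delta$, jointly with $\mathcal B_{\delta,k}$. Moment measures determine the law of a random probability measure, and tightness of the first implies tightness of $\mu_\delta$. The pair $(\mathcal B_\delta,\mu_\delta)$ therefore converges, to a limit that does not depend on $G$. ∎
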